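\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newenvironment{routine}[1]
 {\par\medskip\centerline{\texttt{#1}}\nopagebreak
  \begin{itemize}\small\sffamily\setlength{\itemsep}{0pt}}
 {\end{itemize}}
\newcommand{\Pd}{\mathcal{P}_d(1)}
\newcommand{\FT}{\mathsf{F}}
\newcommand{\IM}{\mathsf{I}}
\newcommand{\dist}{\operatorname{dist}}

\title{Factoring Complex Polynomials\\ at the Cost of a Fourier Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm which computes an $\epsilon$-factorization
of a polynomial of degree $d$ in $O(d\log d+d(\log\log(d/\epsilon))^4)$
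arithmetic operations, with no assumption on the separation or conditioning of
the roots. For inverse polynomial error, and for much smaller errors, the cost
is $O(d\log d)$. Conversely, a factorization whose roots are listed by argument
determines a discrete Fourier transform, so that the leading term cannot be
improved except by improving that transform. In bit complexity, the same
relation holds with integer multiplication.
\end{abstract}

\section*{Introduction}

An \emph{$\epsilon$-factorization} of a monic polynomial $\phi$ of degree $d$
is a list $\lambda_1,\dots,\lambda_d$ for which every coefficient of
$\phi(z)-\prod(z-\lambda_j)$ has modulus less than $\epsilon$. For polynomials
with coefficients of modulus at most $1$, Kim and Sutherland \cite{KS} found one
in
\[
 O\big(d(\log d)^2|\log\epsilon|+d^2(\log d)^2\big)
\]
arithmetic operations, by lifting paths through the branched cover defined by
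$\phi$.

Nearly linear dependence on the degree came later, from Sch\"onhage's splitting
circle method \cite{Sch1}, in the work of Neff and Reif \cite{NR} and of Pan
\cite{Pan}. Pan's bound,
\[
 O\big(d(\log d)^4+d(\log d)^2\log|\log\epsilon|\big),
\]
is the best published one that we know. Renegar \cite{Ren} showed that growth
like $\log|\log\epsilon|$ is unavoidable when the degree is fixed. On the other
hand, Pan's bound remains $O(d(\log d)^4)$ even when $\epsilon$ is a constant.

Moroz \cite{Mor} found a way to profit from low precision. When $b$ bits are
wanted, he covers the unit disk by $O(d/b)$ small disks and approximates the
polynomial on each by one of degree $O(b)$. This isolates the roots in a number
of bit operations which, up to logarithmic factors, is $d$ times the logarithm
of their condition number; see also \cite{IMo}. The condition number is
unbounded, so this does not give a worst case bound for factorization.

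\smallskip
Let $b$ be of the order of $\log(d/\epsilon)$. We show that every polynomial
in the class of \cite{KS} can be factored in
\[
 O\big(d\log d+d(\log b)^4\big)
\]
operations, counting additions and comparisons as well as multiplications and
divisions. This is $O(d\log d)$ whenever $\log b=O((\log d)^{1/4})$, which
includes $\epsilon=2^{-(\log d)^k}$ for every fixed $k$. In that range it saves
a factor of $(\log d)^3$ over Pan's bound. It is also less than the
$O(d(\log d)^2)$ operations which the usual algorithm spends to multiply the
factors back together.

The term $d\log d$ is the cost of discrete Fourier transforms of total length
$O(d)$, and we prove that such a transform is also necessary. Our algorithm lists
the roots by argument, and any algorithm which does so computes an approximate
Fourier transform in $O(d)$ further operations. At inverse polynomial error, the
two problems therefore have the same exponent of $\log d$. In bit complexity,
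factorization has the same exponent as the multiplication of integers. The
faster transforms announced in the preprints \cite{OAI,YL} would lower our count
at inverse polynomial error to $O(d(\log d)^{0.997})$; our proofs do not use
them.

One would like the bound $O(d\log d+d\log b)$ for all $d$ and $b$. We obtain it
only in the range given above, and when $b$ is as large as a power of $d$ we do
not improve on Pan. Also, our optimality statement is a reduction, not an
unconditional lower bound.

\smallskip
Several ingredients come from earlier work. The covering, and the use of a
general root-finder on each piece, are due to Moroz. Local interpolation from an
oversampled transform is familiar from nonuniform Fourier transforms \cite{DR}.
From \cite{KS} we take the idea of making the roots simple by subtracting a
small constant, whose existence is shown by counting critical values. Finding a
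nearby regular value through polynomial approximation is also the idea behind
quantitative transversality \cite{Don}, and perturbation plays a similar part in
eigenvalue algorithms \cite{BGKS,Col}. What we add is a deterministic choice of
two constants, made from the local approximations alone, which conditions all
the roots at once. We then arrange the computation so that everything except
the transforms costs a power of $\log b$ per root.

Section~\ref{sec:prelim} collects the results we quote, an inequality for
critical values, and the covering. Section~\ref{sec:alg} begins with the
algorithm and the main theorem. Each routine is then analyzed in turn, after
which we count operations, prove the converse, and assemble the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Norms, root bounds and costs}

We write $\|f\|$ for the largest modulus of a coefficient of $f$, and $\|f\|_1$
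for the sum of the moduli. As in \cite{KS}, $\Pd$ is the set of monic
polynomials of degree $d$ with $\|\phi\|=1$. We assume $d\ge2$. If
$\deg f\le d$, its \emph{reversal} is $f^*(z)=z^df(1/z)$. A list of complex
numbers is \emph{sorted} if their arguments in $[0,2\pi)$ are nondecreasing,
where $\arg 0=0$. We use the following root bound
\cite[Corollary~6.4k]{Hen}.

\begin{lemma}\label{lem:rootbound}
The roots of $x^n+\sum_{j<n}a_jx^j$ have modulus at most
$2\max_j|a_j|^{1/(n-j)}$.
\end{lemma}

An \emph{arithmetic operation} is an addition, subtraction, multiplication,
division or comparison of real numbers. As in \cite{KS}, the roots of unity
needed for Fourier transforms are available. Bit operations are counted as in
\cite{Pan,KoS}, with the cost of moving a number proportional to its length. In
that model the leading bits of each input coefficient can be read as needed.

Let $\FT(n)$ bound the arithmetic cost of a discrete Fourier transform whose
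length is a power of two not exceeding $n$. Let $\IM(n)$ bound the bit cost of
multiplying $n$-bit integers. We assume that $\FT(n)/n$ is nondecreasing and at
least $1$, that $\FT(2n)=O(\FT(n))$, and the same for $\IM$. Both may be taken to
be $O(n\log n)$, the second by \cite{HvdH}.

\subsection{Known algorithms}\label{sec:known}

The next result is Theorem~2.1.1 of \cite{Pan}.

\begin{theorem}[Pan]\label{thm:pan}
Let $p$ be monic of degree $n\ge2$ with all its roots in the unit disk, and let
$B\ge n\log_2n$. Numbers $x_j$ with
$\|p-\prod(x-x_j)\|_1\le2^{-B}\|p\|_1$ can be computed in
$O(n(\log n)^2((\log n)^2+\log B))$ arithmetic operations, performed with a
precision of $O(B)$ bits.
\end{theorem}

\begin{remark}
Feng and Nir \cite{FN} report that they could not verify part of the precision
accounting in \cite{Pan}. We use the theorem as published, and only as a
subroutine. In our arithmetic bounds it may be replaced by any algorithm of
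cost $n(\log nB)^{O(1)}$, such as that of \cite{NR}. Only the exponent $4$ would
change.
\end{remark}

One can expand a product of $n$ linear factors, evaluate a polynomial of degree
$O(n)$ at $n$ points, or interpolate at $n$ points, in $O(n(\log n)^2)$
arithmetic operations \cite{BM}. We also need two facts about finite precision.

\begin{enumerate}
\item[(B1)] Suppose that the points have modulus $O(1)$ and that the
coefficients or values have modulus $2^{O(n)}$. For interpolation, suppose also
that $\prod_{k\ne l}|x_l-x_k|\ge2^{-O(n)}$ for each $l$. Then each of these three
tasks can be done to within $2^{-cn}$, for any fixed $c$, in
$n^2(\log n)^{O(1)}$ bit operations. See \cite{Kir} and
\cite[Theorem~9 and \S3.1]{KoS}.
\item[(B2)] If $\log N=O(b)$, the Fourier transform of $N$ bounded numbers can be
found to $O(b)$ bits in $O(\IM(Nb))$ bit operations \cite{Sch2}.
\end{enumerate}

\subsection{Critical values and inverse branches}

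A polynomial can have a small derivative only where its value is close to one
of a short list of numbers. The following is a variant of Smale's mean value
inequality \cite{Sm}, with the same proof.

\begin{lemma}\label{lem:koebe}
Let $q$ be a nonconstant polynomial, and let $V$ consist of $q(0)$ and the
critical values of $q$. Then $\dist(q(x),V)\le4|q'(x)|$ whenever $|x|\le1$.
\end{lemma}

\begin{proof}
We may assume that $\kappa=\dist(q(x),V)$ is positive. Over the open disk of
radius $\kappa$ about $q(x)$, the map $q$ is an unbranched cover, so it has a
univalent inverse branch sending $q(x)$ to $x$. By Koebe's $\frac14$-theorem, the
image of this branch contains the disk of radius $\kappa/(4|q'(x)|)$ about $x$.
The image omits $0$, because $q(0)\in V$. Hence this radius is at most
$|x|\le1$.
\end{proof}

\subsection{Rings and charts}\label{sec:charts}

Given $0<\epsilon\le1$, we set
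\[
 b=30+\lceil\log_2(d/\epsilon)\rceil,\qquad \delta=2^{-b}.
\]
Thus $\delta\le2^{-30}\epsilon/d$. Suppose now that $b\le d$. Let $m$ be the least
power of two with $m\ge1024b$, and let $K_*$ be the least power of two with
$K_*\ge d/b$.

We use a version of Moroz's covering \cite{Mor}. The \emph{ring} with parameters
$(K,r)$ is the set of $z$ with $\big||z|-r\big|\le1/(4K)$. We take the
\emph{inner} rings
\[
 K=1,2,4,\dots,K_*,\qquad r=1-\frac3{4K},
\]
and one \emph{outer} ring, with $K=K_*$ and $r=1-1/(4K_*)$. Their union is the
closed unit disk. Each ring has $64K$ \emph{charts}
\[
 \chi(x)=u(r+\rho x),\qquad \rho=\frac5{8K},\quad u^{64K}=1.
\]

\begin{lemma}\label{lem:charts}
The charts have the following properties.
\begin{enumerate}
\item[(a)] Every $z$ with $|z|\le1$ equals $\chi(x)$ for some chart $\chi$ and
some $|x|\le1/2$.
\item[(b)] If $|x|\le1$, then $|\chi(x)|^d\le1/(2\delta)$. For an inner ring,
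moreover, $|\chi(x)|\le1-1/(8K)$.
\item[(c)] There are fewer than $384d/b$ charts, and $\rho\ge\delta$ for each of
them. If $\nu$ is $2m+1$ times the number of charts, then
$\nu\le2^{21}d\le1/(512\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose a ring containing $z$, and the $u$ nearest to $z$ in argument.
Then $|z-ur|\le1/(4K)+\pi/(64K)<\rho/2$. For (b), the number $r+\rho$ is
$1-1/(8K)$ on an inner ring and $1+3/(8K_*)$ on the outer one. The $d$th power of
the latter is at most $e^{3b/8}\le2^{b-1}$. For (c), the number of charts is
$64(3K_*-1)$, and we have $K_*<2d/b$ and $2m+1\le4096b$.
\end{proof}

\section{A factorization algorithm}\label{sec:alg}

\subsection{The algorithm and the main theorem}

The main routine makes small changes in the constant and leading coefficients.
The first change conditions the roots inside the unit circle, and the second,
which is much smaller, conditions those outside. The roots of the resulting
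polynomial $g$ are then found one chart at a time.

\begin{routine}{Main Routine}
\item Input $\phi\in\Pd$ and $\epsilon$. Compute $b$ and $\delta$.
\item If $b>d$, apply Theorem~\ref{thm:pan} to $\phi(2z)/2^d$ with
 $B=\lceil d\log_2d\rceil+2d+b$. Double the results, sort them, output them, and
 stop.
\item Let $f=\delta\phi$.
\item Let $\tau=\texttt{choose-translation}(f,\delta^3)$.
\item Let $\sigma=\texttt{choose-translation}((f-\tau)^*,\delta^6)$.
\item Let $g(z)=f(z)-\tau-\sigma z^d$.
\item Let $\mathcal Y$ consist of $\texttt{find-candidates}(g)$ and the
 reciprocals of $\texttt{find-candidates}(g^*)$.
\item Output $\texttt{remove-duplicates}(\mathcal Y)$.
\end{routine}

In the subroutines, $h$ is a polynomial with $\deg h\le d$ and $\|h\|_1\le2$. The
first one approximates $h\circ\chi$, for every chart, by a \emph{model} $p_\chi$
of degree less than $m$. No other subroutine uses a long transform.

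\begin{routine}{function local-models$(h)$}
\item For each ring $(K,r)$:
 \begin{itemize}
 \item Let $h_K$ be the sum of the terms of $h$ of degree less than $300Kb$.
 \item Let $N=64Km$ and $\omega=e^{2\pi i/N}$. Find $h_K(r\omega^k)$,
  $0\le k<N$, by one Fourier transform.
 \item For each chart $\chi$ of the ring, let $p_\chi$ interpolate
  $h_K\circ\chi$ at the nodes $y_l=r(\omega^l-1)/\rho$, $0\le l<m$.
 \end{itemize}
\item Return all the $p_\chi$.
\end{routine}

The values needed for interpolation are among those computed, since
$\chi(y_l)=ur\omega^l$ and $u$ is a power of $\omega$. A model may have very large
roots, so before factoring it we add a small term of high degree.

\begin{routine}{function small-factor$(p)$}
\item Let $\tilde p(x)=x^{2m}+\delta^{-51}p(x)$.
\item Apply Theorem~\ref{thm:pan} to $\tilde p(4x)/4^{2m}$ with
 $B=2m\log_2(2m)$.
\item Multiply the results by $4$, and return them as $x_1,\dots,x_{2m}$.
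\end{routine}

The next routine replaces each model by a nearby polynomial whose critical
points are known exactly. It then chooses a number away from all the critical
values.

\begin{routine}{function choose-translation$(h,t)$}
\item For each $p_\chi$ in $\texttt{local-models}(h)$:
 \begin{itemize}
 \item Let $(x_j)=\texttt{small-factor}(p_\chi')$.
 \item Define $q_\chi$ by $q_\chi(0)=p_\chi(0)$ and
  $q_\chi'(x)=\delta^{51}\prod(x-x_j)$. Evaluate it at $0$ and at every $x_j$.
 \end{itemize}
\item Let $\mathcal V$ be the list of all these values, together with $h(0)$.
\item Let $J=(0,t)$. While the open interval $J$ contains the real part of a
 member of $\mathcal V$, replace $J$ by an open half which contains at most half
 as many.
\item Return the midpoint of $J$.
\end{routine}

\begin{routine}{function find-candidates$(h)$}
\item For each $p_\chi$ in $\texttt{local-models}(h)$, let
 $(x_j)=\texttt{small-factor}(p_\chi)$, and record $\chi(x_j)$ whenever
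 $|x_j|\le5/8$.
\item Return the recorded points.
\end{routine}

Since the charts overlap, a root may be recorded several times. The last routine
keeps one copy. Each of its tests takes $O(1)$ arithmetic operations on real and
imaginary parts.

\begin{routine}{function remove-duplicates$(\mathcal Y)$}
\item Sort $\mathcal Y$ by argument, as described in Section~\ref{sec:weed}.
\item Regard the list as cyclic, and cut it into blocks wherever the angle
 between neighbors exceeds $\arctan\delta^{20}$.
\item Order a copy of each block by modulus, and cut it into groups wherever the
 ratio of neighboring moduli exceeds $1+\delta^{20}$.
\item Mark one member of each group. Return the marked points in the order of
 the first step.
\end{routine}

\begin{theorem}\label{thm:main}
Let $\phi\in\Pd$, $0<\epsilon\le1$, and $b=30+\lceil\log_2(d/\epsilon)\rceil$.
The algorithm returns a sorted list $\lambda_1,\dots,\lambda_d$ with
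\[
 \Big\|\phi(z)-\prod_{j=1}^d(z-\lambda_j)\Big\|<\epsilon .
\]
In the worst case, the number of arithmetic operations is
\[
 O\big(\FT(d)+d(\log b)^4\big),\qquad\text{and so}\qquad
 O\big(d\log d+d(\log b)^4\big).
\]
It can be carried out in $O\big(\IM(db)+db(\log b)^{O(1)}\big)$ bit operations.
\end{theorem}

\begin{corollary}\label{cor:equiv}
Fix $\alpha>0$. The following are equivalent, where each is asserted for every
fixed $c>0$.
\begin{enumerate}
\item[(i)] For $n$ a power of two, the Fourier transform of $n$ numbers of
modulus at most $1$ can be found to within $n^{-c}$ in $O(n(\log n)^\alpha)$
arithmetic operations.
\item[(ii)] A sorted $d^{-c}$-factorization of any $\phi\in\Pd$ can be found in
$O(d(\log d)^\alpha)$ arithmetic operations.
\end{enumerate}
The following are also equivalent.
\begin{enumerate}
\item[(iii)] Two $L$-bit integers can be multiplied in $O(L(\log L)^\alpha)$ bit
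operations.
\item[(iv)] For every fixed $c>0$, a sorted $d^{-c}$-factorization of any
$\phi\in\Pd$ can be found in $O(L(\log L)^\alpha)$ bit operations, where
$L=d\log_2d$.
\end{enumerate}
\end{corollary}

The proofs are completed in Section~\ref{sec:summary}. In
Sections~\ref{sec:models}--\ref{sec:cost} we assume that $b\le d$.

\subsection{Construction and factorization of the models}\label{sec:models}

\begin{lemma}\label{lem:models}
For every chart, $|h(\chi(x))-p_\chi(x)|\le\delta^{50}$ on $|x|\le1$. This
remains true if the transforms and the coefficients of the $p_\chi$ are computed
only to within $2^{-Cb}$, for a suitable absolute constant $C$.
\end{lemma}

\begin{proof}
On the outer ring $h_K=h$, since $300K_*b>d$. On an inner ring,
Lemma~\ref{lem:charts}(b) shows that the omitted terms contribute at most
\[
 2\Big(1-\frac1{8K}\Big)^{300Kb}\le2e^{-37b}\le\delta^{51}.
\]

Next let $H=h_K\circ\chi$ and $W(x)=\prod_l(x-y_l)$. The nodes satisfy
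$|y_l|\le2\pi m/(N\rho)=\pi/20<1/6$. On $|y|=4$ we have $|\chi(y)|\le1+5/(2K)$,
and hence $|H(y)|\le2e^{750b}$. For $|x|\le1$, Hermite's remainder formula gives
\[
 |H(x)-p_\chi(x)|
 =\left|\frac1{2\pi i}\int_{|y|=4}\frac{W(x)}{W(y)}\,\frac{H(y)}{y-x}\,dy\right|
 \le\frac83\,e^{750b}\Big(\frac7{23}\Big)^m\le\delta^{51},
\]
because $m\ge1024b$. With exact arithmetic, the total error is thus at most
$2\delta^{51}$.

Finally, $r\ge1/4$ gives $|y_l-y_k|\ge4r|l-k|/(N\rho)\ge|l-k|/(40m)$, so
\begin{equation}\label{eq:nodes}
 \prod_{k\ne l}|y_l-y_k|\ge\frac{l!\,(m-1-l)!}{(40m)^{m-1}}
 \ge\frac{(m-1)!}{(80m)^{m-1}}\ge(80e)^{-m}.
\end{equation}
The Lagrange basis polynomials are therefore bounded by $2^{O(b)}$ on the unit
disk. For large enough $C$, the rounding errors add at most $\delta^{51}$.
\end{proof}

By Lemma~\ref{lem:charts}(b),
\begin{equation}\label{eq:sup}
 |h(\chi(x))|\le\delta^{-1}\qquad\text{for }|x|\le1 .
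\end{equation}
Cauchy's estimate then bounds the coefficients of $p_\chi$ by $2\delta^{-1}$. So
$\|p_\chi\|_1$ and $\|p'_\chi\|_1$ are at most $2m^2\delta^{-1}\le\delta^{-4}$, and
the next lemma applies to every call of \texttt{small-factor}.

\begin{lemma}\label{lem:small}
Suppose that $\deg p<m$ and $\|p\|_1\le\delta^{-4}$. Then the output of
$\texttt{small-factor}(p)$ satisfies $|x_j|\le4$ and
\[
 \Big\|p(x)-\delta^{51}\prod_{j=1}^{2m}(x-x_j)\Big\|_1\le\delta^{50}.
\]
\end{lemma}

\begin{proof}
Apart from its leading term, $\tilde p$ has degree less than $m$ and
coefficients of modulus at most $\delta^{-55}\le2^m-1$. By
Lemma~\ref{lem:rootbound}, its roots have modulus less than $4$. So
Theorem~\ref{thm:pan} applies to the rescaled polynomial, whose $1$-norm is at
most $2^{2m}$. Undoing the scaling gives
\[
 \Big\|\tilde p-\prod(x-x_j)\Big\|_1\le4^{2m}2^{2m}2^{-B}\le1 .
\]
A second use of Lemma~\ref{lem:rootbound} now gives $|x_j|\le4$. Since
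$\|\delta^{51}\tilde p-p\|_1=\delta^{51}$, the norm in the statement is at most
$2\delta^{51}$.
\end{proof}

\subsection{Selection of the translations}

The critical points of $h$ are never computed. Those of the $q_\chi$ need not be
close to them, but they suffice to control the derivative of $h$.

\begin{lemma}\label{lem:translate}
Let $\delta^6\le t\le1$, and let $w=\texttt{choose-translation}(h,t)$. Then
$0<w<t$ and $|h(0)-w|\ge t\delta$. For every chart, the function
$H=(h-w)\circ\chi$ satisfies
\[
 |H(x)|+|H'(x)|\ge t\delta\qquad\text{for }|x|\le3/4 .
\]
This remains true if the members of $\mathcal V$ are computed only to within
$\delta^{50}$.
\end{lemma}

\begin{proof}
The list $\mathcal V$ has $n\le\nu+1\le1/(256\delta)$ members. After $k$
bisections, $J$ contains at most $n/2^k$ of their real parts. The final interval
therefore has length at least $t/(2n)$, and
\[
 \dist(w,\mathcal V)\ge\frac t{4n}\ge64t\delta .
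\]
If approximate values were used, the distance from $w$ to the exact values is
still at least $63t\delta$. This proves the claim about $h(0)$.

Integration does not increase the $1$-norm, so Lemma~\ref{lem:small} gives
$\|q_\chi-p_\chi\|_1\le\delta^{50}$. Thus $q_\chi-w$ differs from $H$ by at most
$2\delta^{50}$ on $|x|\le1$. Their derivatives differ by at most $8\delta^{50}$ on
$|x|\le3/4$. The exact list $\mathcal V$ contains $q_\chi(0)$ and every critical
value of $q_\chi$. Hence, by Lemma~\ref{lem:koebe},
\[
 63t\delta\le|q_\chi(x)-w|+4|q'_\chi(x)|
 \le4\big(|H(x)|+|H'(x)|\big)+34\delta^{50}
\]
for $|x|\le3/4$, and the result follows.
\end{proof}

\begin{lemma}\label{lem:g}
The polynomial $g$ of the main routine satisfies $\|g-f\|_1\le\delta^3+\delta^6$
and $\|g\|_1\le2$. Both $|g(0)|$ and $|g^*(0)|$ are at least $\delta^7$. If $G$ is
$g\circ\chi$ or $g^*\circ\chi$ for any chart $\chi$, then
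\begin{equation}\label{eq:transverse}
 |G(x)|+|G'(x)|\ge\delta^7\qquad\text{for }|x|\le3/4 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\|f\|_1\le(d+1)\delta\le1$, so both calls of
\texttt{choose-translation} have admissible inputs, and the bounds on the norms
hold. Since $g^*=(f-\tau)^*-\sigma$, the claims about $g^*$ are
Lemma~\ref{lem:translate} with $t=\delta^6$.

With $t=\delta^3$, the same lemma gives $|g(0)|=|f(0)-\tau|\ge\delta^4$, and
$|H|+|H'|\ge\delta^4$ for $H=(f-\tau)\circ\chi$. Now
$g\circ\chi=H-\sigma\chi^d$, and $|\sigma\chi^d|\le\delta^5/2$ on the unit disk by
Lemma~\ref{lem:charts}(b). The derivative of $\sigma\chi^d$ is therefore at most
$2\delta^5$ on $|x|\le3/4$. So $|G|+|G'|\ge\delta^4-3\delta^5\ge\delta^7$ there.
\end{proof}

\subsection{Location of the roots}

By Lemma~\ref{lem:g}, $g$ has degree exactly $d$ and does not vanish at $0$. To
treat the roots inside and outside the unit circle together, we use the metric
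\[
 D(z,w)=\min\{|s| : e^s=z/w\}
\]
on the nonzero complex numbers. It is unchanged by taking reciprocals.

\begin{lemma}\label{lem:locate}
The roots of $g$ are simple, and any two of them are at $D$-distance at least
$\delta^{11}$. Every root is within $D$-distance $\delta^{33}$ of a member of
$\mathcal Y$, and every member of $\mathcal Y$ is within that distance of a root.
\end{lemma}

\begin{proof}
Let $h$ be $g$ or $g^*$, let $G=h\circ\chi$, and let
$P=\delta^{51}\prod(x-x_j)$ be the factored form of the model $p_\chi$. By
Lemmas~\ref{lem:models} and \ref{lem:small}, $|P-G|\le2\delta^{50}$ on the unit
disk.

Suppose that $|x_0|\le3/4$ and that $x_0$ is a zero of $G$ or of $P$. Then
$|G(x_0)|\le2\delta^{50}$, and so $|G'(x_0)|\ge\delta^7/2$ by
\eqref{eq:transverse}. By \eqref{eq:sup}, the $k$th Taylor coefficient of $G$ at
$x_0$ is at most $4^k\delta^{-1}$. Let $\delta^{42}\le s\le\delta^9$. On the circle
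$|x-x_0|=s$, both $G$ and $P$ differ from $G'(x_0)(x-x_0)$ by at most
\[
 4\delta^{50}+32\delta^{-1}s^2\le36\delta^8s<|G'(x_0)|\,s .
\]
By Rouch\'e's theorem, each of $G$ and $P$ has exactly one zero inside this
circle, counting multiplicity.

Let $\zeta$ be a root of $h$ with $|\zeta|\le1$. By Lemma~\ref{lem:charts}(a), we
can write $\zeta=\chi(x_0)$ with $|x_0|\le1/2$. The choice $s=\delta^9$ shows that
$\zeta$ is simple, and that every other root is at distance at least
$\rho\delta^9\ge\delta^{10}$ from it. Their $D$-distance is then at least
$\delta^{11}$. The choice $s=\delta^{42}$ shows that
$\texttt{find-candidates}(h)$ records a point within $\delta^{42}$ of $\zeta$.
Taking $x_0$ to be a zero of $P$ instead, we see that every recorded point is
within $\delta^{42}$ of some root of $h$.

A root $\zeta$ with $|\zeta|\le1$ satisfies
$\delta^7\le|h(0)|\le\|h\|_1|\zeta|$, so all roots of $h$ have modulus at least
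$\delta^8$. An error of $\delta^{42}$ is thus a $D$-distance of at most
$2\delta^{34}$. In particular, no recorded point is $0$. The lemma follows,
because each root of $g$ either lies in the closed unit disk or is the
reciprocal of a root of $g^*$ which does.
\end{proof}

\subsection{Removal of duplicates}\label{sec:weed}

A general purpose sort would take on the order of $d\log d$ comparisons. We can
do better because each candidate comes with its chart.

\begin{lemma}\label{lem:weed}
The routine \texttt{remove-duplicates} returns a sorted list with exactly one
approximation to each root of $g$. It takes $O(d\log b)$ arithmetic operations.
\end{lemma}

\begin{proof}
Both thresholds, $\arctan\delta^{20}$ for the argument and $\log(1+\delta^{20})$
for the logarithm of the modulus, lie between $\delta^{21}$ and $\delta^{20}$. Two
candidates for the same root are at $D$-distance at most $2\delta^{33}$, so no
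cut separates them. There are at most $2\nu$ candidates, so the angular width of
a block and the $D$-diameter of a group are at most
$4\nu\delta^{20}<\delta^{19}$. By Lemma~\ref{lem:locate}, a group cannot contain
candidates for two different roots. The groups therefore correspond one-to-one
to the roots.

To sort by argument, consider first the candidates from one ring $(K,r)$ for one
of $g$ and $g^*$. Divide the plane into $64K$ equal sectors. If $K\ge2$, the
candidates of a chart lie within $0.4/K$ of the point $ur$, and $r\ge5/8$. So they
fall into $O(1)$ sectors known in advance, and each sector receives candidates
from $O(1)$ charts. The same is trivially true for $K=1$. We can thus assign each
candidate to its sector in $O(1)$ operations, and then sort the $O(m)$ candidates
of each sector in $O(m\log m)$. For $g^*$, taking reciprocals reverses the cyclic
order. Over all rings this costs $O(d\log b)$.

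The list for a ring has length $O(Km)$. Merging these lists in order of
increasing $K$ costs $\sum_KO(Km)=O(d)$.

Finally, a block is narrower than every sector, so it meets at most two sectors
of each ring. There are $O(b)$ rings, and hence a block has $O(b^2)$ members.
Ordering all the blocks by modulus costs $O(d\log b)$.
\end{proof}

\subsection{The error in the product}

Passing from errors in the roots to errors in the coefficients by a termwise
estimate loses a factor exponential in $d$, which is too much at our precision.
The loss is only polynomial if the roots are replaced one at a time.

\begin{lemma}\label{lem:product}
Let $g=c\prod_{j=1}^d(z-\zeta_j)$, and suppose that
$|\lambda_j-\zeta_j|\le\eta|\zeta_j|$ for all $j$, where $d^2\eta\le1$. Then
\[
 \Big\|g-c\prod(z-\lambda_j)\Big\|_1\le2d^2\eta\,\|g\|_1 .
\]
\end{lemma}

\begin{proof}
Let $A=\sum a_jz^j=(z-\zeta)Q$ have degree $d$, with $\zeta\ne0$. For
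$0\le k<d$, the coefficient of $z^k$ in $\zeta Q$ is
\[
 \sum_{j>k}a_j\zeta^{j-k}=-\sum_{j\le k}a_j\zeta^{j-k}.
\]
Its modulus is at most $\|A\|_1$, by the first expression if $|\zeta|\le1$ and by
the second otherwise. So replacing $\zeta$ by a number within $\eta|\zeta|$ of it
changes $A$ by at most $d\eta\|A\|_1$. After $d$ replacements, the total change is
at most $((1+d\eta)^d-1)\|g\|_1\le2d^2\eta\|g\|_1$.
\end{proof}

\subsection{Arithmetic and bit complexity}\label{sec:cost}

The main routine calls \texttt{local-models} four times in all. Each call
concerns $O(d/b)$ charts, with models of degree $O(b)$. The arithmetic costs are
as follows.

\begin{itemize}
\item The transforms have total length $64m(3K_*-1)=O(d)$ per call. Together
with the scaling of the coefficients by powers of $r$, they cost $O(\FT(d))$.
\item Interpolating $p_\chi$, and expanding and evaluating $q_\chi$, cost
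$O(b(\log b)^2)$ per chart. The total is $O(d(\log b)^2)$.
\item A call of \texttt{small-factor} costs $O(b(\log b)^4)$. The total is
$O(d(\log b)^4)$.
\item A bisection needs to examine only those real parts which are still in $J$.
Their number halves each time, so all the bisections cost $O(\nu)=O(d)$.
\item Removing the duplicates costs $O(d\log b)$, and everything else costs
$O(d)$.
\end{itemize}
The sum is $O(\FT(d)+d(\log b)^4)$.

\medskip
For the bit complexity, we first round $f$ to a polynomial with dyadic
coefficients of $O(b)$ bits. We do this with an error of at most $\delta^{10}$ in
the $1$-norm, which preserves $\|f\|_1\le1$. The remaining steps are carried out
as follows.

\begin{itemize}
\item By Lemma~\ref{lem:models}, the transforms are needed only to $O(b)$ bits.
The same is then true of their inputs, since their lengths are $2^{O(b)}$. By
(B2), they cost $O(\IM(db))$ in all.
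\item By \eqref{eq:nodes} and (B1), each model is obtained to the required
accuracy in $b^2(\log b)^{O(1)}$ bit operations. We take its coefficients to be
dyadic, with $O(b)$ bits.
\item Each call of \texttt{small-factor} works with $O(b\log b)$ bits, so it also
costs $b^2(\log b)^{O(1)}$.
\item The polynomial $q_\chi$ is defined exactly by the computed $x_j$, which
have modulus at most $4$. Its coefficients are $2^{O(b)}$, and
Lemma~\ref{lem:translate} needs its values only to within $\delta^{50}$. By (B1),
this costs $b^2(\log b)^{O(1)}$ per chart. The numbers $\tau$ and $\sigma$ are
dyadic with $O(b)$ bits, so $g$ is represented exactly.
\item The members of $\mathcal Y$ have moduli between $\delta^9$ and
$\delta^{-9}$. We round them with relative error $\delta^{35}$, for which the proof
of Lemma~\ref{lem:locate} leaves room. We also round the directions of the
sector boundaries to $O(b)$ bits. What remains consists of $O(d\log b)$
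operations on numbers of $O(b)$ bits, and all its tests are exact.
\end{itemize}
The sum is $O(\IM(db)+db(\log b)^{O(1)})$.

\subsection{Recovering a transform from a factorization}

When $z^d-1$ is perturbed, the displacements of its roots give, to first order,
the Fourier transform of the perturbation.

\begin{lemma}\label{lem:converse}
Let $v(z)=\sum_{j=1}^{d-1}v_jz^j$ with $|v_j|\le1$, and let $0<t<1/(16d)$.
Consider any $t^2$-factorization of $z^d-1+tv(z)\in\Pd$. For each $d$th root of
unity $\omega$, it has exactly one member $\lambda$ with $|\lambda-\omega|<8t$,
and
\[
 \Big|v(\omega)-\frac dt\Big(1-\frac\lambda\omega\Big)\Big|\le100d^2t .
\]
If the factorization is sorted, all these approximations to the $v(\omega)$ are
obtained from it in $O(d)$ arithmetic operations.
\end{lemma}

\begin{proof}
Write $\prod(z-\lambda_j)=z^d-1+tw(z)$. Then $\deg w<d$ and $\|w-v\|<t$. Put
$z=\omega(1+s)$ with $|s|\le8t<1/(2d)$. Then $|z|^d\le2$, and we have
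\[
 |z^d-1-ds|\le64d^2t^2,\qquad |w(z)|\le4d,\qquad |w'(z)|\le4d^2 .
\]
On $|s|=8t$, the product differs from $ds$ by at most $64d^2t^2+4dt<8dt$. By
Rouch\'e's theorem it has exactly one zero $\lambda=\omega(1+s)$ with $|s|<8t$. At
this zero,
\[
 |v(\omega)+ds/t|\le|v(\omega)-w(\omega)|+|w(\omega)-w(\lambda)|+|w(\lambda)+ds/t|
 \le dt+32d^2t+64d^2t,
\]
which proves the inequality.

Since $8t<\sin(\pi/d)$, the $d$ disks lie in disjoint sectors. A sorted list
therefore visits them in their natural order, except that the member near $1$
may come last rather than first. One test decides which.
\end{proof}

\subsection{Conclusion of the proofs}\label{sec:summary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $b>d$. The polynomial $\phi(2z)/2^d$ has $1$-norm at most $2$,
and its roots lie in the unit disk by Lemma~\ref{lem:rootbound}. After the
scaling is undone, the error is at most $2^{d+1-B}<\epsilon$. Since
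$B=O(b\log b)$, Theorem~\ref{thm:pan} and an ordinary sort use $O(d(\log b)^4)$
arithmetic operations, or $db(\log b)^{O(1)}$ bit operations.

Now let $b\le d$. By Lemmas~\ref{lem:locate} and \ref{lem:weed}, the output is
sorted and can be matched with the roots $\zeta_j$ of $g$ so that
$|\lambda_j-\zeta_j|\le\delta^{32}|\zeta_j|$. Let $c$ be the leading coefficient of
$g$, and let $\Pi=\prod(z-\lambda_j)$. Lemmas~\ref{lem:g} and \ref{lem:product}
give
\begin{equation}\label{eq:final}
 \|\delta\phi-c\,\Pi\|_1\le\delta^{10}+\delta^3+\delta^6+4d^2\delta^{32}\le2\delta^3,
\end{equation}
where the first term allows for rounding the input. Comparing leading
coefficients, we find $|c-\delta|\le2\delta^3$. Therefore
\[
 \|\phi-\Pi\|\le\frac{\|\delta\phi-c\,\Pi\|+|c-\delta|\,\|\phi\|}{|c|}
 \le8\delta^2<\epsilon .
\]
The operations were counted in Section~\ref{sec:cost}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
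When $\epsilon=d^{-c}$ we have $b=O(\log d)$, so every fixed power of $\log b$ is
$O((\log d)^\alpha)$. Thus (iii) implies (iv) by the theorem. To see that (i)
implies (ii), recall from Lemma~\ref{lem:models} that the transforms are needed
only to within $d^{-O(1)}$. Those of length greater than $\sqrt d$ are computed by
(i), and the shorter ones by the ordinary fast Fourier transform.

That (ii) implies (i) is Lemma~\ref{lem:converse}, with $d=n$ and $t$ a
sufficiently small fixed power of $1/n$. The constant coefficient is removed
beforehand, and added to each value at the end.

Finally, assume (iv). Given two $L$-bit integers, let $d$ be the least power of
two with $d\log_2d\ge2L$, and write each integer with $d/2$ digits in base $d$.
The convolution of the digits is obtained from three transforms of length $d$
and $d$ multiplications. All the numbers involved are bounded by $d^{O(1)}$. So,
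after scaling, transforms with a sufficiently small inverse polynomial error
determine the convolution exactly, by rounding. Lemma~\ref{lem:converse} provides
these transforms from three factorizations. The remaining work, including the
carries, consists of $O(d)$ operations on numbers of $O(\log d)$ bits. It costs
$O(L\log\log L)$ bit operations, and (iii) follows.
\end{proof}

\begin{remark}
For $b\le d$, the argument leading to \eqref{eq:final} used only that
$\deg f\le d$ and $\|f\|_1\le1$. It therefore factors any such $f$ to within
$2\delta^3$, however small its leading coefficient or large its roots. Also, the
fourth power of $\log b$ comes only from \texttt{small-factor}. If one call of
that routine can be done in $R(b)$ arithmetic operations, the whole algorithm
takes $O\big(\FT(d)+d(\log b)^2+(d/b)R(b)\big)$.
\end{remark}

\end{document}
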